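\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\cl}{\operatorname{cl}}

\begin{document}
\title{Color-critical subgraphs of sparse random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The sparsest large $(k+1)$-critical graphs have average degree about $k+1-2/k$. We show that for every $k\ge3$ this value rises to $2(k-1)$, and no further, if small vertex sets are required to span nearly as few edges as forests. Thus the Alon--Tarsi theorem on the choosability of bipartite graphs holds asymptotically for all locally sparse graphs.

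As a consequence, for $1\ll d\le n^{o(1)}$, with high probability the least average degree of a $(k+1)$-critical subgraph of $G(n,d/n)$ is $2(k-1)+o(1)$, and the least order of such a subgraph is $n/d^{(k-1)/(k-2)+o(1)}$.

We also determine the exponent in the local-global coloring theorem of Erd\H{o}s. For every $k\ge3$ and $1\ll n/s\le n^{o(1)}$, the largest chromatic number of an $n$-vertex graph whose $s$-vertex subgraphs are all $k$-colorable is $(n/s)^{1-1/(k-1)+o(1)}$. For $k=3$ the exponent is $1/2$, where the Kostochka--Yancey bound gives $2/5$.
\end{abstract}

\section{Introduction}

A graph is \emph{$(k+1)$-critical} if it is not $k$-colorable but all its proper subgraphs are. Throughout, $k\ge3$ is the number of colors. Kostochka and Yancey \cite{KY} proved that every $(k+1)$-critical graph $H$ satisfies
\begin{equation}\label{eq:KY}
e(H)\ge \frac{(k+2)(k-1)}{2k}\,v(H)-\frac{(k+1)(k-2)}{2k}.
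\end{equation}
Alon, Kostochka and Shikhelman \cite{AKS} constructed $(k+1)$-chromatic graphs whose $2$-density tends to the coefficient of $v(H)$ in \eqref{eq:KY}. By the theorems of Conlon and Gowers \cite{CG} and Schacht \cite{Sc}, this coefficient determines how small $p$ can be if the random graph $G(n,p)$ is to satisfy the Erd\H{o}s--Stone theorem for some fixed $(k+1)$-chromatic graph. See \cite{AKS,SS} for the role of these graphs in generalized Tur\'an problems.

For much smaller $p$ the chromatic number of $G(n,p)$ is still large, but its $(k+1)$-chromatic subgraphs grow with $n$. This leads to the following question: \emph{how sparse, and how small, can these subgraphs be?}

We show that the answer is governed not by \eqref{eq:KY} but by the constant in the following theorem. Recall that a graph is \emph{$k$-choosable} if it can be properly colored from any lists of size $k$.

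\begin{theorem}[\cite{AT}]\label{thm:AT}
A bipartite graph in which every vertex set $A$ spans at most $(k-1)|A|$ edges is $k$-choosable.
\end{theorem}

Alon, Kostochka, Reiniger, West and Zhu \cite{AKRWZ} showed that this is sharp. They also constructed graphs of arbitrarily large girth that satisfy the same density condition and are not $k$-colorable. In the other direction, Kostochka and Stiebitz \cite{KS} proved that triangle-free $(k+1)$-critical graphs have average degree at least $2k-o(k)$ as $k\to\infty$.

Call a graph \emph{$(N,\eta)$-sparse} if it has at most $N$ vertices and every set $A$ of at most $N^{1-\eta}$ vertices spans at most $(1+\eta)|A|$ edges. This property passes to subgraphs, and sparse random graphs have it. Our main theorem says that it can replace bipartiteness.

\begin{theorem}\label{thm:main}
For every $k\ge3$ and $\epsilon>0$ there are $\eta>0$ and $N_0$ such that the following hold for every $(N,\eta)$-sparse graph $G$ with $N\ge N_0$.
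\begin{enumerate}
\item If every vertex set $A$ spans at most $(k-1-\epsilon)|A|$ edges, then $G$ is $k$-choosable.
\item If $G$ is $(k+1)$-critical, then $e(G)\ge(k-1-\epsilon)v(G)$.
\end{enumerate}
\end{theorem}

For $k=3$ the coefficient $5/3$ in \eqref{eq:KY} becomes $2$, and for large $k$ the coefficient is almost doubled. To show that $k-1$ is best possible we construct small subgraphs that are not $k$-colorable in any graph with small independence number. Here and in what follows,
$$\mu=\frac{k-1}{k-2}.$$

\begin{theorem}\label{thm:small}
For every $k\ge3$ and $\epsilon>0$ the following holds for all large $\rho$. Every graph $G$ on $n\ge\rho^{\mu}$ vertices with $\alpha(G)\le n/\rho$ has a subgraph on at most $n\rho^{-\mu+\epsilon}$ vertices that is not $k$-colorable.
\end{theorem}

The two theorems answer the question above. As usual, w.h.p.\ means with probability tending to $1$ as $n\to\infty$.

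\begin{theorem}\label{thm:random}
For every $k\ge3$ and $\epsilon>0$ there are $C,\xi>0$ such that for $C\le d\le n^{\xi}$ the following hold w.h.p.\ in $G(n,d/n)$.
\begin{enumerate}
\item The least average degree of a $(k+1)$-critical subgraph is within $\epsilon$ of $2(k-1)$.
\item The least order of a $(k+1)$-critical subgraph is more than $nd^{-\mu-\epsilon}$ and at most $nd^{-\mu+\epsilon}$.
\end{enumerate}
\end{theorem}

Let $f_k(n,s)$ be the largest chromatic number of an $n$-vertex graph in which every subgraph on at most $s$ vertices is $k$-colorable. In 1962 Erd\H{o}s \cite{Er} proved that $f_3(n,\delta n)$ is arbitrarily large when $\delta$ is small and $n$ is large. Krivelevich \cite{Kr} used edge bounds for critical graphs to obtain better lower bounds on $f_k$. With \eqref{eq:KY} this method gives $f_3(n,s)\ge(n/s)^{2/5-o(1)}$, see \cite{KY}. Since \eqref{eq:KY} is tight, no bound valid for all critical graphs can give more. We find the correct exponent when $s=n^{1-o(1)}$.

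\begin{theorem}\label{thm:Erdos}
For every $k\ge3$ and $\epsilon>0$ there are $C,\xi>0$ such that for $n^{1-\xi}\le s\le n/C$,
$$(n/s)^{1-\frac1{k-1}-\epsilon}\le f_k(n,s)\le (n/s)^{1-\frac1{k-1}+\epsilon}.$$
The upper bound holds whenever $n^{\epsilon}\le s\le n/C$.
\end{theorem}

The last application concerns proofs of non-colorability. The $k$-colorability of a graph is expressed by the clauses $x_{v,1}\vee\dots\vee x_{v,k}$ for all vertices $v$, and $\neg x_{u,i}\vee\neg x_{v,i}$ for all edges $uv$ and colors $i$. Beame, Culberson, Mitchell and Moore \cite{BCMM} gave upper and lower bounds for backtracking refutations of this formula in $G(n,d/n)$, with different powers of $d$ in the exponent. The next result closes this gap for $d\le n^{o(1)}$.

\begin{corollary}\label{cor:res}
For every $k\ge3$ and $\epsilon>0$ there are $C,\xi>0$ such that for $C\le d\le n^{\xi}$, w.h.p.\ the smallest tree-like resolution refutation of the $k$-colorability of $G(n,d/n)$ has size between $\exp(nd^{-\mu-\epsilon})$ and $\exp(nd^{-\mu+\epsilon})$.
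\end{corollary}

Section 2 collects the standard tools. Theorem \ref{thm:main} is proved in Section 3, and the construction for Theorem \ref{thm:small} is given in Section 4. The remaining results are deduced in Section 5. Section 6 lists some problems that we could not solve.

\section{Auxiliary Results}

We write $e(A)$ for the number of edges inside $A$, and $e(A,B)$ for the number of edges between disjoint sets $A$ and $B$. Colorings are always proper. We use the following Chernoff--Hoeffding bounds (see, e.g., \cite{JLR}).

\begin{lemma}\label{lem:Chernoff}
If $X$ is a sum of independent random variables with values in $[0,g]$, then $\PP(X\le\E X/2)\le e^{-\E X/(8g)}$. If $X$ is the number of elements that a uniformly random $z$-subset of a finite set has in a fixed subset, then $\PP(|X-\E X|\ge\lambda z)\le2e^{-2\lambda^2z}$.
\end{lemma}

The next lemma is the output of the Kleitman--Winston algorithm \cite{KW}. The algorithm repeatedly deletes a vertex of maximum degree. If that vertex belongs to the given independent set, it is recorded in $T$ and its neighbors are deleted too.

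\begin{lemma}\label{lem:KW}
Suppose that in an $n$-vertex graph every set of at least $u$ vertices induces a subgraph of maximum degree at least $\Delta$. Then to each set $T$ of at most $n/\Delta$ vertices one can assign a set $C(T)$ of fewer than $u$ vertices, so that every independent set lies in some $T\cup C(T)$.
\end{lemma}

\begin{lemma}\label{lem:first}
For every $c>1$ there is $\beta>0$ with the following property. If $d\ge1$ and $s=\beta nd^{-c/(c-1)}$ tends to infinity, then w.h.p.\ every set $A$ of at most $s$ vertices of $G(n,d/n)$ satisfies $e(A)\le c|A|$.
\end{lemma}

\begin{proof}
For small $\beta$, the probability that some set of size $a\le s$ spans more than $ca$ edges is at most
$$\Big(\frac{en}{a}\Big)^a\Big(\frac{2ad}{n}\Big)^{ca}=\Big(e2^c\beta^{c-1}(a/s)^{c-1}\Big)^a\le2^{-a}(a/s)^{c-1}.$$
The sum over $a$ is $O(s^{1-c})=o(1)$.
\end{proof}

As in \cite{KY,AKS}, it is convenient to work with potentials. For a graph $G$ with lists $L$ and a set $A\subseteq V(G)$, let
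$$\pi_\epsilon(A)=\sum_{v\in A}\big(|L(v)|-1-\epsilon\big)-e(A).$$
This function is submodular. We call $(G,L)$ \emph{$\epsilon$-light} if $\pi_\epsilon(A)\ge0$ for all $A$. In that case all lists have size at least $2$. Moreover, with $m=\lfloor1/\epsilon\rfloor+1$,
\begin{equation}\label{eq:three}
\text{every path on $m$ vertices contains a vertex whose list has size at least $3$,}
\end{equation}
since otherwise its vertex set would have potential at most $m(1-\epsilon)-(m-1)<0$.

\begin{lemma}\label{lem:extend}
Suppose that $\pi_\epsilon(B)\le\pi_\epsilon(B')$ for all $B'\supseteq B$. Take any $L$-coloring of $G[B]$, and for $v\notin B$ obtain $L'(v)$ from $L(v)$ by removing the colors of the neighbors of $v$ in $B$. Then $(G-B,L')$ is $\epsilon$-light.
\end{lemma}

\begin{proof}
A set $A$ disjoint from $B$ has potential at least $\pi_\epsilon(A)-e(A,B)$ with respect to $L'$. This equals $\pi_\epsilon(A\cup B)-\pi_\epsilon(B)\ge0$.
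\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We prove a more general statement, in which the lists may have different sizes.

\begin{proposition}\label{prop:list}
For every $k\ge3$ and $0<\epsilon<1$ there are $\eta>0$ and $N_0$ such that the following holds. If $G$ is $(N,\eta)$-sparse with $N\ge N_0$, all lists have size at most $k$, and $(G,L)$ is $\epsilon$-light, then $G$ is $L$-colorable.
\end{proposition}

Part 1 of Theorem \ref{thm:main} is the case where all lists have size $k$. For Part 2, give every vertex the list $\{1,\dots,k\}$ and let $B$ minimize $\pi_\epsilon$. If $B\ne V(G)$, then $G[B]$ is $k$-colorable, and its coloring extends to $G$ by Lemma \ref{lem:extend} and Proposition \ref{prop:list}. Hence $B=V(G)$, and $\pi_\epsilon(V(G))\le\pi_\epsilon(\emptyset)=0$, as required.

The proposition rests on three lemmas. An \emph{arc} is an ordered pair $(p,u)$ of adjacent vertices, with \emph{tail} $p$ and \emph{head} $u$.

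\begin{lemma}\label{lem:depth}
For $k\ge3$, $0<\epsilon<1$ and $D\ge2$ there are $\theta\in[1/2,1)$ and a positive integer $K$ with the following property. Let $(G,L)$ be $\epsilon$-light, with maximum degree at most $D$ and lists of size at most $k$, and let $\sigma$ be an $L$-coloring of $G$. Then every arc can be given a nonnegative integer depth so that:
\begin{enumerate}
\item for every arc $(p,u)$ there is a color $b(p,u)\in L(u)\setminus\{\sigma(u)\}$ such that $\dep(u,w)<\dep(p,u)$ for all arcs $(u,w)$ with $w\ne p$ and $\sigma(w)=b(p,u)$;
\item $\dep(u,w)<\dep(p,u)+K$ for all arcs $(p,u)$ and $(u,w)$;
\item for every integer $t\ge0$, at most $\theta^tDv(G)$ arcs have depth at least $t$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:order}
Let $(F,L)$ be $\epsilon$-light, let $m$ be as in \eqref{eq:three}, let $\ell$ be a positive integer, and put $\gamma=\frac1{5(2\ell+m)}$. Suppose that $A\subseteq V(F)$ satisfies
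\begin{equation}\label{eq:closed}
e(B)+e(B,A)\le(1+\gamma)|B|\qquad\text{for all }B\subseteq V(F)\setminus A.
\end{equation}
Then there are a set $A'\subseteq V(F)\setminus A$ with $e(A,A')=0$ and an ordering of $V(F)$ starting with $A\cup A'$, such that:
\begin{enumerate}
\item every vertex outside $A\cup A'$ either has at most one earlier neighbor, or has exactly two earlier neighbors and a list of size at least $3$ (we then call it a \emph{joint});
\item on any path that is increasing in this ordering, any two joints are separated by at least $\ell$ vertices that are not joints.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:bounded}
Proposition \ref{prop:list} holds for graphs of maximum degree at most $D$, with $\eta$ and $N_0$ depending also on $D$.
\end{lemma}

Here is the plan. We color all vertices but one, give the last vertex a color, and repair the resulting conflicts. A repair may create further conflicts. Lemma \ref{lem:depth} shows that on a tree this process would die out, and that it would do so quickly except in a small set of vertices. Inside that set we repair at random, which changes only $N^{1-c}$ vertices for some $c>0$. The whole repair is therefore confined to $N^{1-\eta}$ vertices. By Lemma \ref{lem:order}, the cycles in such a set disturb it only rarely.

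The operator $\Phi$ below is the whitening procedure of Parisi \cite{Pa}. Its connection with recoloring on trees was studied by Semerjian \cite{Se}. The count that produces the constant $k-1$ is related to the edge bound for uniquely colorable graphs \cite{Xu}. Coloring random graphs by successive repairs appears, for example, in \cite{Ef}, and decompositions into long paths like that of Lemma \ref{lem:order} are used in \cite{GGH}.

\begin{proof}[Proof of Lemma \ref{lem:depth}]
For a set $S$ of arcs, let $\Phi(S)$ consist of those $(p,u)\in S$ such that for every $b\in L(u)\setminus\{\sigma(u)\}$ there is an arc $(u,w)\in S$ with $w\ne p$ and $\sigma(w)=b$. Put $\lambda=\epsilon/(2kD)$. We first show that
\begin{equation}\label{eq:contract}
|\Phi(S)|\le(1-2\lambda)|S|\qquad\text{for every }S.
\end{equation}

Let $A$ be the set of heads of arcs in $S$, so that $|A|\ge|S|/D$. Call $u\in A$ \emph{stable} if all arcs of $S$ with head $u$ lie in $\Phi(S)$. Every edge of $G[A]$ that has an arc in $S$ divides one unit of charge equally among the tails of its arcs in $S$.

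Let $u$ be stable and let $b\in L(u)\setminus\{\sigma(u)\}$. There is an arc $(u,w)\in S$ with $\sigma(w)=b$, and $w\in A$. If $(w,u)\notin S$, then $u$ receives a full unit from $uw$. Otherwise $(w,u)\in\Phi(S)$, so there is a second arc $(u,w')\in S$ with $\sigma(w')=b$, and $u$ receives at least $1/2$ from each of $uw$ and $uw'$. Summing over $b$, every stable vertex $u$ receives at least $|L(u)|-1$. Therefore
$$\sum_{u\text{ stable}}(|L(u)|-1)\le e(A)\le\sum_{u\in A}(|L(u)|-1)-\epsilon|A|.$$
So at least $\epsilon|A|/k$ vertices of $A$ are not stable. Each is the head of an arc in $S\setminus\Phi(S)$, and \eqref{eq:contract} follows.

Let $\Psi(S)$ be the set of arcs whose head is the tail of an arc in $S$. Then $|\Psi(S)|\le D|S|$. Put $\theta=1-\lambda$ and choose $K$ with $D\theta^K\le\lambda$. Start with the sequence $(S_t)_{t\ge0}$ in which $S_0$ is the set of all arcs and the other terms are empty, and iterate the map
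$$S'_0=S_0,\qquad S'_{t+1}=\Phi(S_t)\cup\Psi(S_{t+K}).$$
Since $\Phi$ and $\Psi$ are monotone, each term can only grow under iteration, and the inclusions $S_0\supseteq S_1\supseteq\cdots$ are preserved. The bounds $|S_t|\le\theta^t|S_0|$ are preserved as well, because $(1-2\lambda)\theta^t+D\theta^{t+K}\le\theta^{t+1}$. Thus the iteration reaches a fixed point with only finitely many nonempty terms.

Define the depth of an arc to be the largest $t$ for which it lies in $S_t$ at this fixed point. Part 3 is immediate. An arc of depth $t$ lies in $S_t\setminus\Phi(S_t)$, which gives Part 1, and it does not lie in $\Psi(S_{t+K})$, which gives Part 2.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:order}]
The hypotheses pass to induced subgraphs containing $A$. We use induction on the size of $B=V(F)\setminus A$, the case $B=\emptyset$ being trivial. If a component of $F$ is disjoint from $A$, delete it, apply induction, and add its vertices to $A'$. If a vertex of $B$ has degree at most $1$, delete it, apply induction, and place it last.

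Suppose that neither case applies. By \eqref{eq:closed},
$$\sum_{v\in B}(\deg_F v-2)+e(B,A)\le2\gamma|B|,$$
and all terms are nonnegative. Hence at least $(1-2\gamma)|B|$ vertices of $B$ have degree $2$. They induce a union of paths, since a cycle among them would be a component disjoint from $A$. Two edges leave each of these paths, and they end in $A$ or at vertices of $B$ of degree at least $3$. For the latter vertices $\deg_F v\le3(\deg_F v-2)$, so there are at most $6\gamma|B|$ such edges and at most $3\gamma|B|$ paths. One of the paths has at least $(1-2\gamma)/(3\gamma)\ge2\ell+m$ vertices.

Take a subpath $P$ with exactly $2\ell+m$ vertices. By \eqref{eq:three}, one of its middle $m$ vertices, say $u$, has a list of size at least $3$. Order $F-P$ by induction. Then add the two parts of $P-u$, each from its outer end towards $u$, and finally add $u$. The only new joint is $u$. An increasing path from another joint to $u$ must contain one of the two parts of $P-u$, and each has at least $\ell$ vertices.
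\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:bounded}]
Assume $D\ge2$. Logarithms in this proof are in base $2$. Take $\theta,K$ from Lemma \ref{lem:depth} and $m$ from \eqref{eq:three}, and put
$$\ell=\max\{4m,2K\},\qquad\gamma=\frac1{5(2\ell+m)},\qquad c=\frac1{5m\log D},\qquad c'=\frac{c\log(1/\theta)}{4\log D}\le\frac c4.$$
Fix $0<\eta<\min\{c',\gamma/4\}$, let $N$ be large, and put $M=N^{1-\eta}$. Implicit constants depend only on $k,\epsilon,D$.

Let $G$ be a counterexample with the fewest vertices for this $N$. Then $\deg v\ge|L(v)|\ge2$ for every $v$. In particular $e(G)\ge v(G)$, so by lightness some list has size at least $3$, and hence $e(G)\ge v(G)+1$. Sparseness now gives
\begin{equation}\label{eq:large}
v(G)\ge\min\{M,1/\eta\}>2/\gamma.
\end{equation}
Fix a vertex $r$ and an $L$-coloring $\sigma$ of $G-r$, and apply Lemma \ref{lem:depth} to $G-r$ and $\sigma$.

For a set $Y$ of at most $M$ vertices, a \emph{closure} of $Y$ is a set $A$ maximizing $e(A)-(1+\gamma)|A|$ subject to $Y\subseteq A$ and $|A|\le M$. Sparseness and comparison with $Y$ give $(\gamma-\eta)|A|\le(1+\gamma)|Y|$, so $|A|\le2|Y|/\gamma$. By maximality, \eqref{eq:closed} holds in $F=G[Z]$ whenever $A\subseteq Z$ and $|Z|\le M$.

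Let $t=\lfloor c\log N/(4\log D)\rfloor$, and let $A_0$ be a closure of $\{r\}$. Let $A_1$ be a closure of the set consisting of $A_0$, the neighbors of $r$, and the heads of all arcs of depth at least $t$. By Part 3 of Lemma \ref{lem:depth} this set has $O(N^{1-c'})$ vertices, so $A_1$ is defined and
$$|A_1|=O(N^{1-c'}).$$

We apply the following \emph{repair procedure} twice. Its input is an induced subgraph $F$, a set $A\ni r$ satisfying \eqref{eq:closed} in $F$, and an $L$-coloring $\tau$ of $F[A]$. Take $A'$ and the ordering from Lemma \ref{lem:order}, put $\tau=\sigma$ on $A'$, and consider the other vertices $u$ in order. If no earlier neighbor $p$ has $\tau(p)=\sigma(u)$, put $\tau(u)=\sigma(u)$. Otherwise call $u$ \emph{changed}, call one such $p$ its \emph{cause}, and let $\tau(u)$ be a color in $L(u)$ not used by $\tau$ on the earlier neighbors. Such a color exists by Part 1 of Lemma \ref{lem:order}, and the result is an $L$-coloring of $F$. Since $\sigma$ is proper, every cause is either changed or in $A$.

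\medskip\noindent{\bf The first repair.}
By \eqref{eq:large} we have $A_0\ne V(G)$, so $G[A_0]$ has an $L$-coloring $\tau$. Run the procedure with $F=G[A_1]$ and $A=A_0$, giving each changed vertex a uniformly random available color. Put $x(u)=1$ for $u\in A_0$, and for $u\in A_1\setminus A_0$ put
$$x(u)=\max_{b\ne\sigma(u)}\PP(\tau(u)=b).$$
If $u\notin A_0$ lies in $A'$ or has no earlier neighbor, then $x(u)=0$. For any other $u\notin A_0$,
$$x(u)\le\frac{x(p)}{|L(u)|-1}\qquad\text{or}\qquad x(u)\le2\max\{x(p),x(p')\},$$
according to whether $u$ has one earlier neighbor $p$ or is a joint with earlier neighbors $p,p'$.

Suppose $x(u)>0$. Moving repeatedly to an earlier neighbor with the largest value of $x$, we obtain an increasing path from $A_0$ to $u$. Let it have $j$ vertices outside $A_0$, of which $j_1$ are joints and $j_2$ have lists of size at least $3$. Then $j_1\le j/\ell+1$ by Lemma \ref{lem:order} and $j_2\ge j/m-1$ by \eqref{eq:three}. Consequently
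$$x(u)\le2^{j_1}2^{-(j_2-j_1)}\le8\cdot2^{-j/(2m)}.$$

There are $O(\sqrt N)$ vertices within distance $\log N/(2\log D)$ of $A_0$. Every other vertex $u$ of $A_1$ is changed with probability at most $kx(u)\le8kN^{-1/(4m\log D)}$. We can therefore fix an $L$-coloring $\tau$ of $G[A_1]$ for which
$$X=\{r\}\cup\{u\in A_1\setminus\{r\}:\tau(u)\ne\sigma(u)\}$$
has at most $N^{1-c}$ elements.

\medskip\noindent{\bf The second repair.}
Let $Z$ consist of $A_1$ and all vertices within distance $2(t+K)$ of $X$. Since $D^{2t}\le N^{c/2}$,
$$|Z|\le|A_1|+|X|D^{2(t+K)+1}=O(N^{1-c'}),$$
so $|Z|\le M$. Run the procedure with $F=G[Z]$ and $A=A_1$. This time a changed vertex $u$ that is not a joint receives the color $b(p,u)$, where $p$ is its cause. This color is defined because $A_1$ contains all neighbors of $r$, so that $p\ne r$. It is available because it differs from $\sigma(u)=\tau(p)$. Changed joints receive any available color.

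Tracing causes back from a changed vertex $u$ gives an increasing path $u_0,u_1,\dots,u_j=u$, where $u_0\in A_1$ and the other vertices are changed. Here $u_0\in X$, since $\tau(u_0)=\sigma(u_1)\ne\sigma(u_0)$. The arc $(u_0,u_1)$ has depth at most $t-1$, since $u_1\notin A_1$.

Compare the depths of $(u_{i-1},u_i)$ and $(u_i,u_{i+1})$. If $u_i$ is not a joint, then $\sigma(u_{i+1})=\tau(u_i)=b(u_{i-1},u_i)$, so the depth drops by at least $1$. If $u_i$ is a joint, the depth rises by at most $K-1$. At most $(j-1)/\ell+1$ of the vertices $u_1,\dots,u_{j-1}$ are joints. Hence
$$0\le\dep(u_{j-1},u_j)\le t-1-(j-1)+K\Big(\frac{j-1}{\ell}+1\Big)\le t+K-1-\frac{j-1}2,$$
and so $j<2(t+K)$.

Thus $Z$ contains all neighbors of the changed vertices and of $X$. Using $\tau$ on $Z$ and $\sigma$ elsewhere gives an $L$-coloring of $G$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:list}]
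Fix an integer $D>4k^2/\epsilon$, and take $\eta,N_0$ from Lemma \ref{lem:bounded} for $k$, $\epsilon/2$ and $D$. For fixed $N$ we use induction on $v(G)$. Let $Y$ be the set of vertices of degree greater than $D$. As $e(G)\le kv(G)$, we have $|Y|\le2kv(G)/D$. Let $B$ minimize $\pi_{\epsilon/2}$ among the sets containing $Y$. Since $(G,L)$ is $\epsilon$-light,
$$\frac\epsilon2|B|\le\pi_{\epsilon/2}(B)\le\pi_{\epsilon/2}(Y)\le k|Y|,$$
so $|B|<v(G)$. Color $G[B]$ by induction. By Lemma \ref{lem:extend}, the graph $G-B$ with the remaining lists is $(\epsilon/2)$-light. Its maximum degree is at most $D$, so Lemma \ref{lem:bounded} completes the coloring.
\end{proof}

\section{Construction of small subgraphs that are not $k$-colorable}

We choose a small set $S$ such that every coloring of $S$ forbids the same $k-2$ colors on a large set of vertices, and then use odd walks to exclude the last two colors. Removing colors by passing to neighborhoods goes back to Wigderson \cite{Wi}; see \cite{BCMM} for related algorithms on random graphs. The difficulty here is that one small subgraph must work for all colorings of $S$. The following lemma provides the required uniformity.

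\begin{lemma}\label{lem:tests}
For all $\theta,\zeta,Q>0$ there is $b>0$ such that the following holds for large $\rho$, with $J=\lfloor\zeta\ln\rho\rfloor$. Suppose that each element $y$ of a finite set $Y$ has at most $\rho^Q$ \emph{options}, and that there is a nonempty family of \emph{tests}, each of which is passed or failed by every option. Assume that for any $J$ tests, not necessarily distinct, all but at most $\theta|Y|$ elements have an option passing all of them.

Then each $y$ has a set $P_y$ of its options with the following property. For every test, for all but at most $2\theta|Y|$ elements $y$, the set $P_y$ is nonempty and at least $b|P_y|$ of its members pass the test.
\end{lemma}

\begin{proof}
Start with $P_y$ equal to the set of all options of $y$. Call $y$ \emph{poor} for a test if the number of members of $P_y$ that pass it is positive but less than $b|P_y|$. As long as some test has more than $\theta|Y|$ poor elements, remove from every $P_y$ the options that fail this test.

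Each round lowers $\sum_y\ln\max\{1,|P_y|\}$ by more than $\theta|Y|\ln(1/b)$. So there are at most $Q\ln\rho/(\theta\ln(1/b))$ rounds, and this is at most $J-1$ if $b$ is small enough. At the end, consider any test. Applying the assumption to it and the tests already used, we see that at most $\theta|Y|$ of the sets $P_y$ have no member passing it. At most $\theta|Y|$ other elements are poor for it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
Put
$$\kappa=\frac1{k-2},\qquad\delta=\frac{\min\{\epsilon,\kappa\}}{k+6},\qquad R=\rho^\delta,\qquad J=\Big\lfloor\frac{\ln R}{\ln(2k)}\Big\rfloor,\qquad a=\frac n\rho,\qquad h=a\rho^{-\kappa}=n\rho^{-\mu}.$$
Then $h\ge1$, $hR^{k+6}\le a$ and $(2k)^J\le R$. Asymptotic notation refers to $\rho\to\infty$, with constants depending only on $k$ and $\epsilon$. Suppose, for a contradiction, that every subgraph on at most $hR^{k+6}$ vertices is $k$-colorable.

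\subsubsection*{Step 1: Bounding the degrees}

We claim that some set $W_0$ of at least $n/(4k)$ vertices induces a subgraph of maximum degree less than $\rho^3$. If not, then $f=n/\rho^3>1$, and Lemma \ref{lem:KW} gives at most $(e\rho^3)^f$ sets $C(T)$, each of size less than $n/(4k)$. Let $U$ be a random set of $\lceil f\sqrt\rho\,\rceil\le h$ vertices. By Lemma \ref{lem:Chernoff} and the union bound, with positive probability $|U\cap C(T)|\le|U|/(2k)$ for all $T$. Then $\alpha(G[U])\le f+|U|/(2k)<|U|/k$, so $G[U]$ is not $k$-colorable. This proves the claim.

\subsubsection*{Step 2: Forbidding $k-2$ colors}

For $j=0,\dots,k-2$ we construct sets $S_j,W_j\subseteq W_0$ and a constant $\theta_j>0$, independent of $\rho$ and $G$, such that
\begin{equation}\label{eq:sizes}
|S_j|=O(hR^{j+6}),\qquad|W_j|=\Omega(n\rho^{-j\kappa}R^{5j}),
\end{equation}
and the following holds.
\begin{quote}
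$(*)$ For every $k$-coloring $\phi$ of $G[S_j]$ there are a set $C_\phi\subseteq W_j$ with $|C_\phi|\ge\theta_j|W_j|$ and a set of $j$ colors, such that every vertex of $C_\phi$ has a neighbor in $S_j$ of each of these colors.
\end{quote}
Note that \eqref{eq:sizes} implies $|S_j|\le a$ and $|W_j|=\Omega(aR^5)$ for all $j\le k-2$.

Start with $S_0=\emptyset$ and $\theta_0=1$. Given $S_j$ and $W=W_j$ with $j<k-2$, put $\theta=\theta_j/3$ and $t=\lceil aR^2\rceil=o(|W|)$. Any $J$ colorings of $G[S_j]$ partition $W$ into at most $R$ \emph{classes}, according to membership in their sets $C_\phi$. We first find $T\subseteq W$ with $|T|\le t$ such that in each of these partitions
\begin{equation}\label{eq:dominate}
\text{all but at most $\theta|W|$ vertices have a neighbor in $T$ from their own class.}
\end{equation}

Form $T$ by sampling $t$ vertices of $W$ independently and uniformly, one at a time. Fix a partition. Call a vertex \emph{uncovered} while it is neither equal nor adjacent to a sampled vertex of its class. The samples that were uncovered when chosen form an independent set in each class, so there are at most $aR$ of them. As long as more than $\theta|W|/2$ vertices are uncovered, the next sample is uncovered with conditional probability at least $\theta/2$. Hence the probability that more than $\theta|W|/2$ vertices remain uncovered is at most
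$$\PP\big(\mathrm{Bin}(t,\theta/2)\le aR\big)\le e^{-\theta t/16}.$$
There are at most $k^{Ja}=e^{o(t)}$ partitions, and $t\le\theta|W|/2$. So some $T$ satisfies \eqref{eq:dominate} for all of them.

Apply Lemma \ref{lem:tests} with $Y=W$. The options of $y$ are its neighbors in $T$, of which there are fewer than $\rho^3$. The tests are the $k$-colorings $\phi$ of $G[S_j]$. An option $x$ of $y$ passes $\phi$ if $C_\phi$ contains both or neither of $x$ and $y$. The assumption of the lemma is \eqref{eq:dominate}.

For each $y$ with $P_y\ne\emptyset$ choose $x(y)\in P_y$ independently and uniformly. Call $y$ \emph{$\phi$-good} if both $y$ and $x(y)$ lie in $C_\phi$. The expected number of $\phi$-good vertices is at least $b\theta|W|$. Since $|S_j|=o(|W|)$, Lemma \ref{lem:Chernoff} lets us fix the choices so that every $\phi$ has at least $b\theta|W|/2$ good vertices.

Split the fibers of the map $y\mapsto x(y)$ into at most $2t$ groups, each of size at most $\lceil|W|/t\rceil$. Keep each group independently with probability $q=\rho^{-\kappa}R^{j+5}\le1$. By Markov's inequality, with probability at least $1/2$ we keep at most $8qt$ groups and at most $4q|W|$ vertices. For a fixed $\phi$, the probability that fewer than $qb\theta|W|/4$ of the $\phi$-good vertices are kept is $e^{-\Omega(qt)}$, by Lemma \ref{lem:Chernoff}. As $qt\ge hR^{j+7}$, we have $|S_j|=o(qt)$. So there is an outcome that meets both upper bounds and keeps at least $qb\theta|W|/4$ good vertices for every $\phi$.

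Let $W_{j+1}$ be the set of kept vertices and let $S_{j+1}=S_j\cup\{x(y):y\in W_{j+1}\}$. These sets satisfy \eqref{eq:sizes}. Consider a $k$-coloring of $G[S_{j+1}]$, with restriction $\phi$ to $S_j$. If $y\in W_{j+1}$ is $\phi$-good, then $x(y)\in C_\phi$, so the color of $x(y)$ is not among the $j$ colors given by $(*)$. At least a $1/k$ fraction of these vertices $y$ see the same new color on $x(y)$. Thus $(*)$ holds with $\theta_{j+1}=b\theta/(16k)$.

\subsubsection*{Step 3: Odd walks}

Now let $S=S_{k-2}$, $W=W_{k-2}$, $\theta=\theta_{k-2}/4$ and $\ell=\lceil1/\delta\rceil$.

To each $C\subseteq W$ assign a subset $C^*$ as follows. Starting with $C$, as long as the current set contains a nonempty independent set $I$ with fewer than $R|I|$ neighbors in the current set, delete $I$ and these neighbors. The union of the sets $I$ is independent, so $|C\setminus C^*|\le(R+1)a$. We claim that for $I\subseteq C^*$,
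\begin{equation}\label{eq:odd}
\text{if $G[C^*]$ has no odd walk of length at most $2\ell+1$ with both ends in $I$, then $|I|\le h$.}
\end{equation}
Indeed, let $I_i$ be the set of ends of walks of length $i$ in $G[C^*]$ that start in $I$. The sets $I_0,\dots,I_\ell$ are independent, so $|I_{i+1}|\ge R|I_i|$ for $i<\ell$. Hence $|I|\le a/R^\ell\le h$.

Any $J$ colorings of $G[S]$ partition $W$ into at most $2^J$ classes, as in Step 2. Call a vertex \emph{exceptional} for this partition if it lies in $C\setminus C^*$, where $C$ is its class. There are at most $R(R+1)a=o(|W|)$ exceptional vertices. Let $Z$ be a random subset of $W$ of size $z=\lceil hR^{k+5}\rceil$. Since $J|S|=o(z)$, Lemma \ref{lem:Chernoff} and the union bound let us fix $Z$ with two properties: it has at most $\theta z/2$ exceptional vertices for each partition, and $|Z\cap C_\phi|\ge3\theta z$ for each $\phi$.

Apply Lemma \ref{lem:tests} with $Y=Z$. The options of $y$ are the odd walks in $G[W]$ of length at most $2\ell+1$ that start at $y$ and end in $Z$. There are at most $\rho^{6\ell+6}$ of them. The tests are the $k$-colorings $\psi$ of $G[S\cup Z]$, and we write $C_\psi$ for the set given by $(*)$ for the restriction of $\psi$ to $S$. A walk passes $\psi$ if its ends have the same color and $C_\psi$ contains all or none of its vertices.

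To check the assumption of the lemma, take $J$ tests. Split $Z$ into at most $(2k)^J\le R$ cells according to the class and the $J$ colors of each vertex. By \eqref{eq:odd}, each cell has at most $h$ nonexceptional vertices with no option passing all $J$ tests. So at most $\theta z/2+Rh\le\theta z$ vertices have no such option, as required.

Choose $y\in Z$ uniformly and, if $P_y\ne\emptyset$, choose a walk from $P_y$ uniformly. For each $\psi$, with probability at least $b\theta$ we obtain a walk inside $C_\psi$ whose ends have the same color under $\psi$. There are at most $k^{2z}$ tests. Hence some collection of $O(z)$ walks contains such a walk for every $\psi$.

The sets $S$ and $Z$ and these walks have $O(z)$ vertices in total, which is less than $hR^{k+6}$. Take a $k$-coloring of the subgraph they induce, and let $\psi$ be its restriction to $S\cup Z$. By $(*)$, the walk chosen for $\psi$ uses only two colors. But its length is odd and its ends have the same color, a contradiction.
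\end{proof}

\section{The case of random graphs}

Throughout this section $G\sim G(n,d/n)$ with $C\le d\le n^\xi$, where $C$ is sufficiently large and $\xi$ is sufficiently small. The usual first moment bound gives $\alpha(G)\le3n\ln d/d$ w.h.p. Moreover, for any fixed $0<\eta<1$, Lemma \ref{lem:first} with $c=1+\eta$ shows that $G$ is w.h.p.\ $(n,\eta)$-sparse if $\xi\le\eta^2/3$. So Theorem \ref{thm:main} and Proposition \ref{prop:list} apply to all subgraphs of $G$, with $N=n$.

\begin{proof}[Proof of Theorem \ref{thm:random}]
Choose $c>1$ with $k-1-\epsilon/2<c<k-1$ and $c/(c-1)<\mu+\epsilon$. By Theorem \ref{thm:main}, w.h.p.\ every $(k+1)$-critical subgraph $H$ of $G$ has $e(H)>cv(H)$. By Lemma \ref{lem:first} it then has more than $\beta nd^{-c/(c-1)}\ge nd^{-\mu-\epsilon}$ vertices. This gives both lower bounds.

For the upper bounds let $c'=k-1+\epsilon/2$, and choose $0<\epsilon'<\epsilon$ with $\mu-\epsilon'>c'/(c'-1)$. Apply Theorem \ref{thm:small} with $\epsilon'/2$ and $\rho=d/(3\ln d)$. It gives a $(k+1)$-critical subgraph $H$ on at most $nd^{-\mu+\epsilon'}$ vertices. By Lemma \ref{lem:first}, $e(H)\le c'v(H)$.
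\end{proof}

In the last paragraph every subgraph of $H$ satisfies the same edge bound, and $H$ is $(n,\eta)$-sparse. Hence the constant $k-1$ cannot be increased in either part of Theorem \ref{thm:main}.

\begin{proof}[Proof of Theorem \ref{thm:Erdos}]
Put $x=n/s$ and let $\epsilon'>0$ be sufficiently small. Note that $1/\mu=1-1/(k-1)$.

For the lower bound take $d=x^{1/(\mu+\epsilon')}$. By Theorem \ref{thm:random}, w.h.p.\ all subgraphs of $G$ on at most $s$ vertices are $k$-colorable, while $\chi(G)\ge d/(3\ln d)\ge x^{1/\mu-\epsilon}$.

For the upper bound let $s\ge n^\epsilon$, and consider an $n$-vertex graph whose subgraphs on at most $s$ vertices are $k$-colorable. Let $x_0$ be a large integer constant. For an induced subgraph on $n'\ge x_0s$ vertices put $\rho=(n'/s)^{1/(\mu-\epsilon')}$. Then $n'\rho^{-\mu+\epsilon'}=s$ and $n'\rho^{-\mu}=s\rho^{-\epsilon'}\ge1$. By Theorem \ref{thm:small}, this subgraph has an independent set of size more than $n'/\rho\ge n'x^{-1/(\mu-\epsilon')}$. Remove such sets until fewer than $x_0s$ vertices remain, and color the remainder with $kx_0$ colors. The number of colors used is at most
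$$x^{1/(\mu-\epsilon')}\ln x+1+kx_0\le x^{1/\mu+\epsilon}.$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:res}]
The upper bound follows by exhaustive search on the small subgraph given by Theorem \ref{thm:random} with $\epsilon/2$.

For the lower bound we use two known facts about formulas whose clauses have at most $k$ literals. First, let $w>k$, and suppose there is a nonempty family of partial assignments, each to at most $w$ variables, with these properties: no member falsifies a clause, the family is closed under restriction, and every member with fewer than $w$ variables extends within the family to any further variable. Then every resolution refutation contains a clause with at least $w$ literals \cite{AD}. Second, in that case every tree-like refutation has size at least $2^{w-k}$ \cite{BW}.

Give all vertices the list $\{1,\dots,k\}$, and let $\delta>0$ be small. By Lemma \ref{lem:first} with $c=k-1-2\delta$, w.h.p.\ $\pi_\delta(A)\ge\delta|A|$ for all sets $A$ of size at most $s=nd^{-\mu-\epsilon/2}$. Put $w=\lfloor\delta s/(2k)\rfloor$. For $|X|\le w$ let $\cl(X)$ minimize $\pi_\delta$ among the supersets of $X$ of size at most $s$, and choose it as large as possible. Then $\delta|\cl(X)|\le\pi_\delta(X)\le k|X|$, so $|\cl(X)|\le s/2$ and $\cl(\emptyset)=\emptyset$.

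If $X\subseteq Y$ and $|Y|\le w$, then submodularity and the choice of $\cl(X)$ give $\pi_\delta(\cl(X)\cup\cl(Y))\le\pi_\delta(\cl(Y))$. Hence $\cl(X)\subseteq\cl(Y)$. By Lemma \ref{lem:extend} and Proposition \ref{prop:list}, applied in $G[\cl(Y)]$, every $k$-coloring of $G[\cl(X)]$ extends to $G[\cl(Y)]$.

Now take all assignments to at most $w$ variables that agree with a $k$-coloring of $G[\cl(X)]$, where $X$ is the set of vertices they mention. This family has the required properties, and $2^{w-k}\ge\exp(nd^{-\mu-\epsilon})$.
\end{proof}

\section{Concluding remarks and open problems}

\begin{itemize}
\item We do not know whether large girth can replace local sparseness in Theorem \ref{thm:main}. If it can, then the graphs of \cite{AKRWZ} are asymptotically the sparsest $(k+1)$-chromatic graphs of large girth for every $k$. Lemma \ref{lem:depth} needs neither assumption. The obstacle is that a repair may spread far beyond the scale of the girth.

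\item Theorem \ref{thm:Erdos} does not determine the exponent for $s=n^\sigma$ with $\sigma<1$ fixed, although the ratio of the exponents in its two bounds tends to $1$ as $\sigma\to1$. For example, together with \cite{KY} it gives
$$n^{1/5-o(1)}\le f_3(n,\sqrt n)\le n^{1/4+o(1)}.$$
We conjecture that the upper bound is the truth.

\item Some upper bound on $d$ is necessary in Theorem \ref{thm:random}, since the graphs of \cite{AKS} appear in $G(n,p)$ once $p\ge n^{-2k/((k+2)(k-1))+\epsilon}$. It would be interesting to find the least density and the least order of a $(k+1)$-critical subgraph in the range between.

\item Tur\'an problems in $G(n,p)$ for families of forbidden graphs are proposed in \cite{AKS}. Let $\mathcal H_s$ be the family of $(k+1)$-chromatic graphs on at most $s$ vertices. Theorem \ref{thm:random} locates the largest $s$ for which $G(n,d/n)$ is itself $\mathcal H_s$-free. Is it true that for $s\ge nd^{-\mu+\epsilon}$ and $1\ll d\le n^{o(1)}$, w.h.p.\ every $\mathcal H_s$-free subgraph contains at most a $1-1/k+o(1)$ fraction of the edges?
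\end{itemize}

\end{document}
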